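\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\en}{\operatorname{end}}

\begin{document}
\title{Infinite circuits in random Eulerian partitions:\\
continuity of the phase transition of the interchange process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The cycles of the interchange process on $\Z^d$ are the circuits of a uniformly random partition of an Eulerian digraph. We prove that, for every $d\ge3$, the density of infinite cycles is a continuous function of time. In particular, all cycles are finite at the critical time. We also obtain some general inequalities for random circuit partitions.
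\end{abstract}

\section{Introduction}

Pair the edges at each vertex of an Eulerian graph uniformly at random; in a digraph, match incoming arcs with outgoing ones. This splits the graph into circuits, and counting Eulerian circuits amounts to finding the probability that there is just one. For digraphs this is done by the BEST theorem \cite{BEST}. McKay and Robinson \cite{MR} treated complete graphs, and Isaev \cite{Isaev} found the order of this probability for simple graphs with linear algebraic connectivity. A randomized approximation scheme is now known for all graphs \cite{CL}.

On a lattice, short circuits occur everywhere, and the question becomes when and how unbounded circuits appear. The standard model for this question is the interchange process. We show that its infinite circuits appear continuously. This is the analogue, for random permutations, of the absence of percolation at criticality.

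The model has no known monotonicity, and there is no small parameter near the transition. The idea of the proof is that a single infinite circuit forces the presence, on a large scale, of an Eulerian digraph with large degrees and strong connectivity between neighbouring blocks. This property is local, so it survives a small change of the parameter. It also implies that most arcs lie on infinite circuits.

The main result is stated and compared with earlier work in Section 2. Section 3 contains general lemmas on random circuit partitions, and Section 4 describes the infinite cycles. The auxiliary digraph is introduced in Section 5, where we state a lemma whose proof is postponed to Section 8. Its finite circuits are bounded in Section 6. The main result is derived in Section 7.

\section{The density of infinite cycles}

Let every edge of $\Z^d$ carry an independent Poisson process of rate $1$ on $[0,\beta)$. Its points are called \emph{links}. Performing the corresponding transpositions in order of time gives a random permutation $\pi$ of $\Z^d$. Identifying the times $0$ and $\beta$, we view the cycles of $\pi$ as paths in space-time. Equivalently, take Poisson processes of rate $2$, and regard their points as the vertices of a digraph with all in-degrees and out-degrees equal to $2$. The cycles are then the circuits of a uniformly random partition of this digraph. Put
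\begin{equation}
\theta(\beta)=\Pb(0\text{ lies on an infinite cycle of }\pi),\qquad
\beta_c=\inf\{\beta:\theta(\beta)>0\}.
\end{equation}

\begin{Theorem}\label{main}
Let $d\ge3$. Then $\theta$ is continuous on $[0,\infty)$. In particular, the set of times at which infinite cycles exist is open, and if $\beta_c<\infty$ then almost surely all cycles are finite at $\beta=\beta_c$.
\end{Theorem}

T\'oth \cite{Toth} connected this process with the quantum Heisenberg ferromagnet, and conjectured that infinite cycles appear when $d\ge3$. Elboim and Sly \cite{ES} proved their existence for $d\ge5$ and large $\beta$. The transition itself has been studied on complete graphs \cite{Schramm} and on trees \cite{Angel,Hammond}. We know of no previous proof of its continuity on $\Z^d$ for any $d\ge3$. For percolation on $\Z^3$ the corresponding statement was announced only recently \cite{OAI}.

As in percolation theory \cite{GM}, we proceed by finding a finite-size criterion. The sources of the individual ideas are indicated where they are used.

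\section{Some basic properties of random circuit partitions}

A \emph{network} is a finite digraph whose arcs may have free ends, called sources and sinks, and whose vertices have equal in-degree and out-degree. A \emph{transition} at a vertex is a bijection from its incoming to its outgoing arcs. Given transitions at all vertices, each source $x$ starts a trail, called a \emph{strand}, which ends at a sink $\en(x)$. The remaining arcs form circuits.

In the first two lemmas all vertices are \emph{switches}, meaning that they have in-degree $2$. Their transitions are independent, with arbitrary laws. Write $\nabla_vF=F-\E_vF$, where $\E_v$ averages over the transition at $v$. Comparing different explorations is in the spirit of the decision tree arguments of \cite{GZ}.

\begin{Lemma}\label{explore}
Let switches $v_1,v_2,\dots$ be revealed adaptively, generating the filtration $(\F_n)$. Let $\G$ be generated by the strands from a fixed set of sources, and let $\chi_v$ indicate that none of these strands visits $v$. Then, for any function $F$ of the transitions,
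\begin{equation}
\sum_n\E\bigl|\E[\chi_{v_n}\nabla_{v_n}F\mid\F_n]\bigr|^2\le\E\Var(F\mid\G).
\end{equation}
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{explore}]
Reveal the strands first and $v_1,v_2,\dots$ afterwards. The transition at $v_n$ is new exactly when $\chi_{v_n}=1$. Hence the martingale $\E[F\mid\G\vee\F_n]$ has increments $\E[\chi_{v_n}\nabla_{v_n}F\mid\G\vee\F_n]$. Now use their orthogonality and Jensen's inequality.
\end{proof}

\begin{Lemma}\label{conc}
Let $I$ be a set of sources, $f$ a complex function on the sinks, and $X=\sum_{x\in I}f(\en(x))$. Then
\begin{equation}\label{var}
\Var X\le\sum_{x\in I}\E|f(\en(x))|^2.
\end{equation}
If $f$ takes values in $\{0,1\}$ and $\mu=\E X$, then
\begin{equation}\label{tail}
\Pb(X\le\mu/2)\le2e^{-\mu/70}.
\end{equation}
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{conc}]
Reveal the strands from $I$ in turn, one switch at a time. Suppose that the strand from $x$ arrives at a new switch $v$. If the other incoming arc of $v$ is fed by another source in $I$, then $X$ does not depend on the transition at $v$. Otherwise $X-f(\en(x))$ does not depend on it. So
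\[
\nabla_vX=\chi_v\nabla_vf(\en(x)),
\]
where $\chi$ refers to the sources $I\setminus\{x\}$.

Let $A_x$ be the predictable quadratic variation of $\E[X\mid\F_n]$ accumulated during the turn of $x$. Apply Lemma \ref{explore} conditionally on the past. At any moment of this turn, the expected remainder of $A_x$ is at most the current conditional expectation of $|f(\en(x))|^2$. This proves (\ref{var}).

Now let $f$ be an indicator. Condition on the start of the turn of $x$, and put $u=\E f(\en(x))$. The expected remainder of $A_x$ never exceeds $1$, so expanding the power gives $\E A_x^j\le j!\,u$ for $j\ge1$. By the Cauchy--Schwarz inequality,
\[
\E e^{A_x/8-f(\en(x))}\le(1+u/3)^{1/2}\bigl(1-(1-e^{-2})u\bigr)^{1/2}\le1.
\]
Thus $A=\sum_xA_x$ satisfies $\E e^{A/8-X}\le1$, and $\Pb(A>8\mu,\ X\le\mu/2)\le e^{-\mu/2}$. The martingale has increments bounded by $1$. Freedman's inequality \cite{Freedman} states that $\Pb(X\le\mu-a,\ A\le b)\le e^{-a^2/(2a+2b)}$. Take $a=\mu/2$ and $b=8\mu$.
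\end{proof}

We apply these lemmas to the interchange process cut at a given set of space-time points. Each cut creates a source and a sink, and we put $f=0$ on strands that never end. This is justified by discretizing time and exhausting $\Z^d$ by boxes. The links in any given region may be held fixed. We may also make each point of $\Z^d\times\{0\}$, independently, a \emph{trap} that ends a strand: a trap is a switch between the line and an auxiliary arc leading to a sink.

In the next lemma the degrees are arbitrary, and the transitions are independent and uniform. Identify all sources and sinks with one point $\infty$. Let $H$ be the set of arcs lying on strands. For a real function $f$ on the vertices with $f(\infty)=0$, consider the Laplacian form
\begin{equation}
\En(f)=\sum_{(u,v)\in H}(f(u)-f(v))^2.
\end{equation}

\begin{Lemma}\label{closed}
Let $\eta>0$, and let $U$ be a fixed set of $j$ arcs whose heads are distinct vertices. With probability at most $\eta^{j/2}$, both of the following hold:
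\begin{enumerate}
\item[(a)] $U\cap H=\emptyset$;
\item[(b)] every $f$ that exceeds $\eta$ on at least $j/2$ of these heads has $\En(f)>j$.
\end{enumerate}
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{closed}]
Cut the arcs of $U$, creating $j$ new sources and $j$ new sinks. Condition on the set of arcs that now lie on strands, and discard the other arcs. The transitions are then uniform among those that produce no circuit. The same remains true after some strands are revealed and deleted.

At any such stage, let $u(e)$ be the probability that the strand through the arc $e$ ends at a new sink. Fix all transitions except the one at $v$. Call an outgoing arc of $v$ an exit if it leads to a sink without returning to $v$. Permuting the exits creates no circuit. So the strand through any incoming arc of $v$ finally leaves by a uniformly random exit. Therefore $u$ has one value $f(v)$ on all incoming arcs of $v$. The mean of $u$ over the outgoing arcs is also $f(v)$, since a transition is a bijection. Put $f(v)=0$ if no arcs remain at $v$. Telescoping gives
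\begin{equation}\label{energy}
\sum_v\ \sum_{e\text{ out of }v}(u(e)-f(v))^2+\sum_{e\text{ from a source}}u(e)^2
=\sum_{e\text{ into a sink}}u(e)^2\le j.
\end{equation}

Repeat the following step $\lceil j/2\rceil$ times. Choose a remaining new source with the least value of $u$, then reveal and delete its strand. Call the step successful if this value is at most $\eta$ and the strand ends at a new sink. Each step succeeds with conditional probability at most $\eta$.

If (a) holds, every revealed strand ends at a new sink and no arc of $H$ is deleted. Then (\ref{energy}) gives $\En(f)\le j$ at every step. At least $j/2$ new sources remain before each step, so if (b) holds too, all steps succeed.
\end{proof}

\section{The infinite cycles}

From now on $\beta$ is fixed and $\theta=\theta(\beta)>0$. Let $X_n=\pi^n(0)$, and let $\Pb_\infty$ be the law conditioned on this orbit being infinite. By the mass transport principle, the configuration seen from $X_n$ is stationary in $n$.

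Let $Q=\{0,\dots,R\}^d$ and $Q_u=Q+u$. Let $k$ be the number of infinite cycles meeting $Q$, and put
\begin{equation}
W=W(R)=\E k.
\end{equation}
When the process is cut at $Q\times\{0\}$, there are exactly $k$ incoming and $k$ outgoing infinite strands.

The \emph{window} of $u$ consists of the edges meeting $Q_u$ during the times $[0,\tau]$. We take $\tau<\beta$ so small that a window is empty with probability at least $1-1/(4|Q|)$. Each permutation of $Q_u$ has a positive probability of being produced by the links of the window, with no link on an edge leaving $Q_u$. Thinning these events with an independent mark at $u$, we obtain an event of some probability $\varepsilon=\varepsilon(R,\tau)>0$ on which this permutation is exactly uniform. When it occurs, we call $u$ a \emph{mixer}.

Given that $u$ is a mixer, the strands outside its window have the same law as when the window is empty. Hence, if $W\ge1$,
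\begin{equation}\label{Wprime}
W':=\E[k\mid0\text{ is a mixer}]\in[W/2,\,2W].
\end{equation}
Filling a sufficiently short empty window also shows that any permutation of a finite set can be inserted at time $0$ without affecting almost sure statements. We call this \emph{surgery}. The following lemma is of the same kind as results in \cite{LS,Quas}.

\begin{Lemma}\label{erg}
Let $g(x)$, $x\in\Z^d$, be a bounded translation-covariant function of the links and marks, and let $p\in\mathbb T^d=(\mathbb R/2\pi\Z)^d$. Then, in $L^2(\Pb_\infty)$,
\[
\frac1s\sum_{n<s}g(X_n)e^{ip\cdot X_n}\longrightarrow
\begin{cases}\E_\infty g(0),&p=0,\\0,&p\ne0.\end{cases}
\]
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{erg}]
By stationarity and approximation, we may assume that $g$ is local. By the ergodic theorem, the averages of $g(x)e^{ip\cdot x}$ along an infinite cycle converge, and they have the same limit in both directions. Surgery joins the past of one infinite cycle to the future of any other. So the limit is the same for all infinite cycles. Translation by $z$ multiplies this common limit by $e^{ip\cdot z}$. Since translations are mixing, it is constant if $p=0$ and zero otherwise.
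\end{proof}

\begin{Lemma}\label{many}
There are infinitely many infinite cycles. Consequently $W\to\infty$ as $R\to\infty$.
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{many}]
Their number is almost surely constant. Suppose that it equals $j<\infty$. Choose $Q$ meeting all of them with probability at least $1-\gamma$. Let $Q'$ be a distant translate of $Q$ along an axis, and cut the process at both cubes at time $0$.

The probability that a finite cycle meets both cubes tends to zero with their distance. So does the probability that there are strands both from $Q$ to $Q'$ and from $Q'$ to $Q$. Indeed, surgery in the two cubes would join such strands into a finite cycle, at a cost independent of the distance.

Let $X$ count the strands from $Q$ to $Q'$. Then $X\le j$ with probability $1-o(1)$. Except with probability $2\gamma+o(1)$, either every infinite cycle visits $Q$ and afterwards $Q'$, giving $X=j$, or every one does the opposite, giving $X=0$. The two cases are equally likely, by reflection. Thus $\Var X\ge j^2/5$ for small $\gamma$.

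Cut the process also outside a much larger box. Apart from $Q$, there are now two families of sources: those in $Q'$ and the outer ones. In both cases above, $X$ equals the number of strands from $Q'$ to the outer sinks. It also equals the number of strands from the outer sources to $Q$. So $\E\Var(X\mid\G)\le3\gamma j^2$ for the $\sigma$-field $\G$ of either family.

If $\nabla_vX\ne0$, one incoming arc of $v$ is fed by $Q$, and the other by exactly one of the two families. Hence $\nabla_vX=(\chi'_v+\chi''_v)\nabla_vX$, where $\chi'$ and $\chi''$ refer to these families. Reveal all switches in any order. Lemma \ref{explore} and the triangle inequality give $\Var X\le12\gamma j^2$, a contradiction for small $\gamma$.
\end{proof}

Let $T,T_1,T_2,\dots$ be independent geometric variables on $\{1,2,\dots\}$ with mean $t$. Define
\begin{equation}
f_t(p)=\E_\infty e^{ip\cdot X_T}.
\end{equation}
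This function is real, by symmetry.

\begin{Lemma}\label{indep}
(a) $\Pb_\infty(v\text{ lies on the cycle of }0)\to0$ as $|v|\to\infty$.

(b) As $t\to\infty$, we have $f_t\to0$ uniformly outside any neighbourhood of $0$. For every fixed $j$, uniformly in $p$,
\begin{equation}\label{power}
\E_\infty e^{ip\cdot X_{T_1+\dots+T_j}}=f_t(p)^j+o(1).
\end{equation}
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{indep}]
Fix a large $R$. Let $g(x)$ count the mixers $u$ for which $x$ is the first point of $Q_u$ on an infinite cycle. Mass transport gives $\E_\infty g(0)=\varepsilon W'/\theta$. Given everything outside its window, a mixer matches its incoming and outgoing infinite strands uniformly.

(a) It suffices to treat the event $\mathcal A_v$ that $v$ lies on the forward orbit. By Lemma \ref{erg}, for large $s$ its probability is close, uniformly in $v$, to
\[
\frac{\theta}{\varepsilon W's}\sum_{n<s}\E_\infty[g(X_n);\mathcal A_v].
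\]
Move the origin to the mixer. The starting point becomes the point $x$ lying $n$ steps before the end of one of the $k$ incoming infinite strands. Up to an error $o(1)$ as $|v|\to\infty$, the event requires that $x+v$ lie on the matched outgoing strand. This has conditional probability at most $1/k$. So the displayed expression is at most $1/W'+o(1)$. Let $R\to\infty$ and use Lemma \ref{many}.

(b) The $L^2$ norm of $s^{-1}\sum_{n<s}e^{ip\cdot X_n}$ is continuous in $p$ for fixed $s$. For $p\ne0$ it tends to zero as $s\to\infty$. Split the range of $T_1+\dots+T_j$ into intervals of length $s$. By compactness, both $f_t$ and the left side of (\ref{power}) tend to zero uniformly away from $p=0$.

It remains to treat $p\to0$, $t\to\infty$. Put
\[
\Phi=\E_Te^{-ip\cdot X_{-T_1-\dots-T_{j-1}}},\qquad \Psi=\E_Te^{ip\cdot X_T},
\]
where $\E_T$ averages over the geometric variables. The left side of (\ref{power}) equals $\E_\infty\Phi\Psi$. Both factors change by $o(1)$ under a bounded shift along the cycle. By Lemma \ref{erg}, we may therefore weight the expectation by $g(0)/\E_\infty g(0)$. Moving the origin to the mixer, we get
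\[
\E_\infty\Phi\Psi=\frac1{W'}\,\E\Bigl[\frac1k\sum_a\Phi_a\sum_b\Psi_b\Bigm|0\text{ is a mixer}\Bigr]+o(1).
\]
Here $a$ and $b$ range over the incoming and outgoing infinite strands, and the integrand is zero if $k=0$.

Apply (\ref{var}) to the sources in $Q$, with traps of density $1/t$. Take $f(y)=e^{ip\cdot y}$ at traps and $f=0$ on $Q$. Finite strands contribute $o(1)$, so $\Var\sum_b\Psi_b\le W+o(1)$. The case $p=0$ gives
\begin{equation}\label{vark}
\Var k\le W.
\end{equation}
Thus $\|\sum_b\Psi_b-\psi k\|_2\le2\sqrt W+o(1)$ for a deterministic $\psi$. Conditioning on a mixer at most doubles the second moment. It follows that
\[
\E_\infty\Phi\Psi=\psi\,\E_\infty\Phi+O(W^{-1/2})+o(1).
\]
Taking $\Phi=1$ identifies $\psi$ with $f_t(p)$, up to the same error. Let $R\to\infty$ and use induction on $j$.
\end{proof}

\section{The process expressed as a digraph of large degree}

Fix $\alpha\in(0,1/10]$, and let $R$ be large. Choose $R'\ge10R$. Call $x\in Q_u$ a \emph{far entrance} of $u$ unless its backward path returns to $Q_u\times\{0\}$ while staying within distance $R'$ of $u$. Let $D_u$ be the number of far entrances. As $R'\to\infty$, $D_0$ decreases to $k$. By (\ref{Wprime}) and (\ref{vark}), we can fix $R'$ so that
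\begin{equation}\label{D}
\E[D_0\mid0\text{ is a mixer}]<3W,\qquad
\E[D_0^2\mid0\text{ is a mixer}]<5W^2.
\end{equation}

Given an integer $\ell\ge1$ and a set $B\subset\Z^d\cap[-\ell,\ell]^d$, define the \emph{blocks} $B_z=B+4\ell z$ for $z\in\Z^d$. Given $\rho<\varepsilon$, declare each site a \emph{candidate} with probability $\rho/\varepsilon$, independently of everything else. A candidate is \emph{isolated} if no other candidate lies within distance $3R'$. A \emph{hub} is an isolated candidate that lies in a block and is a mixer. Put $N=\rho|B|$.

Let $\Gamma$ be the digraph whose vertices are the hubs, and whose arcs are the pieces of cycles between successive passages through windows of hubs. Half-infinite pieces are arcs from or to infinity. All in-degrees and out-degrees equal $|Q|$. Given the hubs and the links outside their windows, the transitions of $\Gamma$ are independent and uniform. An arc is \emph{long} if it ends at a far entrance. In particular, every arc between different hubs is long.

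For parameters $c_0$ and $t$, call the block $B_z$ \emph{sound} if the following conditions hold.
\begin{enumerate}
\item[(i)] It has between $0.9N$ and $2N$ hubs, and at most $4WN$ long arcs enter them.
\item[(ii)] Let $z'$ be any neighbour of $z$. For all sets of hubs $A\subset B_{z'}$ and $A'\subset B_z$ of size at least $\alpha N/4$, at least $c_0WN$ arcs go from $A$ to $A'$ while staying within distance $t^3$ of $B_z$.
\end{enumerate}

\begin{Lemma}\label{sound}
There is $c_0=c_0(d,\alpha)\in(0,\alpha)$ with the following property. For every sufficiently large $R$ there are arbitrarily large $t$, and $B,\ell,\rho$ with $\ell=O(t)$, $\rho=O(1/t)$ and $N\ge t^{1/3}$, such that
\begin{equation}
\Pb(B_0\text{ is not sound})\le\exp(-t^{1/20}).
\end{equation}
\end{Lemma}

The proof is given in Section 8. It is essential that $c_0$ does not depend on $R$.

\section{The insignificant part: finite circuits}

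Call a hub \emph{poor} if at least $c_0W/4$ of the long arcs entering it lie on finite circuits. Call a block \emph{good} if it is sound and has at most $\alpha N$ poor hubs. In this section the process runs for any time $\beta'>\tau$, while all the parameters above keep their values. The constants $c,C$ depend only on $d$ and $\alpha$.

\begin{Lemma}\label{criterion}
Suppose that $\Pb(B_0\text{ is not sound})\le2\exp(-t^{1/20})$. If $W\ge W_0(d,\alpha)$ and $t$ is large enough, then $B_0$ is good with probability at least $1-\alpha$.
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{criterion}]
Identify all hubs outside a finite set of blocks with $\infty$, and count only the circuits avoiding $\infty$ in the definition of poor hubs. Let $H$ consist of all the other arcs. By monotone convergence it suffices to prove the bound in this setting, where Lemma \ref{closed} applies. We use a renormalization along binary trees, as in \cite{Rath}.

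\medskip\noindent\emph{Step 1: medians.}
Fix a large odd integer $L=L(d)\ge2^{200}$. The $0$-cells are the blocks. The $n$-cells are cubes of $L^d$ cells of level $n-1$, tiling space so that one of them, $x_n$, is centred at $B_0$. Distances between cells are measured in units of their own level. An $n$-cell is \emph{good} if its bad $(n-1)$-cells fit in a cube of side $\sqrt L$. Fix such a cube, and call the subcells outside it the \emph{bulk}. The bulk is connected.

Let $f$ be a function on the hubs with $f(\infty)=0$. For a good block $y$, let $m(y)$ be a median of $f$ over its hubs that are not poor. For a good $n$-cell, let $m$ be a median of $m$ over its bulk. We always choose medians that are attained. Write $\En_S$ for the part of $\En(f)$ coming from arcs with both ends in the region $S$.

Let $y'$ be a good block and $y$ a neighbouring block. Suppose that $f\ge a$ on at least $\alpha N/4$ hubs of $y$. By (ii), at least $c_0WN$ arcs lead from these hubs to hubs of $y'$ that are not poor and have $f\le m(y')$. At most $2N\cdot c_0W/4$ of those arcs are outside $H$. Hence
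\begin{equation}\label{base}
(a-m(y'))_+^2\le\frac{2\,\En_{y\cup y'}}{c_0WN}.
\end{equation}

We claim that neighbouring good $n$-cells satisfy
\begin{equation}\label{med}
(m(x)-m(x'))^2\le8^{-n}\,\frac{2\,\En_{x\cup x'}}{c_0WN}.
\end{equation}
For $n=0$ this follows from (\ref{base}). For $n\ge1$, suppose that $m(x)\ge m(x')$. Choose uniformly a bulk cell of $x$ with $m\ge m(x)$, and independently a bulk cell of $x'$ with $m\le m(x')$. Join them by changing one coordinate at a time. The path has length $O_d(L)$ and visits any given subcell with probability $O_d(L^{1-d})$. So it meets the two excluded cubes with probability $O_d(L^{1-d/2})\le1/2$. Apply the induction hypothesis and the Cauchy--Schwarz inequality along the paths that avoid them, and average. The constant of level $n-1$ is multiplied by $O_d(L^{2-d})\le1/8$, which proves (\ref{med}).

\medskip\noindent\emph{Step 2: trees.}
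A \emph{tree} of height $n$ has an $n$-cell as its root. Each node $x$ of level $i\ge1$ has two children of level $i-1$, at distance at least $10$ from each other, lying in $x$ or in a neighbouring $i$-cell. There are at most $C^{2^n}$ trees with a given root. Distinct nodes of one level are at distance at least $10$.

Soundness depends only on the configuration within distance $2t^3$ of a block. Let $i$ be minimal with $L^i\ge10t^3$. For leaves with distinct ancestors of level $i$, the soundness events are independent. Each such ancestor has $2^i\le t^{1/40}$ leaves. So, for a fixed tree and large $t$,
\begin{equation}\label{unsound}
\Pb(\text{at least half of the leaves are not sound})\le\exp(-t^{1/50}2^n).
\end{equation}
Every bad cell is the root of a tree inside it whose leaves are all bad. Far from the origin there are no poor hubs. By (\ref{unsound}) and the Borel--Cantelli lemma, all noncentral subcells of $x_n$ are good for large $n$. Then $x_n$ is good as well.

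Suppose that $B_0$ is bad. There is then a largest $n$ such that $x_{n+1}$ contains a bad $n$-cell, and all subcells of $x_i$ are good for $i\ge n+2$. In particular, $x_{n+1}$ is good. Walk inside it from its bulk towards a bad subcell. Let $x$ be the first bad cell met, and $x'$ the preceding good one.

We grow a tree from $x$, attaching to every node a good neighbour. The bad cell $x$ has two bad subcells at distance at least $\sqrt L-1$. As $L$ is large, they can be joined to the bulk of $x'$ by two paths of subcells in $x\cup x'$ at distance at least $10$ from each other. Follow each path from the bulk. Its first bad cell $y$ becomes a child of $x$, and the preceding cell is its good neighbour $y'$. Continue in this way down to level $0$.

A path of good subcells joins $y'$ to a cell attaining $m(x')$. So, if $x$ has level $i$, then (\ref{med}) gives
\[
(m(y')-m(x'))^2\le C8^{-i}\En_{x\cup x'}/(WN).
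\]
Likewise $(m(x_i)-m(x_{i+1}))^2\le C8^{-i}\En(f)/(WN)$ for $i>n$, and $m(x_i)=0$ for large $i$. Hence the neighbour $x'$ of the root has $m(x')^2\le C8^{-n}\En(f)/(WN)$. A node of level $i$ has $2^i$ leaves, and the regions $x\cup x'$ of one level are disjoint. The triangle inequality in $\ell^2$ therefore gives, for every $f$,
\begin{equation}\label{hardy}
\sum_{\text{leaves }y}m(y')^2\le\frac{C\,\En(f)}{WN}.
\end{equation}

\medskip\noindent\emph{Step 3: leaves with many poor hubs.}
Fix a tree and a set $S$ containing at least half of its leaves. Condition on the hubs and the links outside their windows, and suppose that all blocks of $S$ are sound. Let $\mathcal B$ be the event that Step 2 produces this tree. On $\mathcal B$, every block of $S$ has at least $a=\lceil\alpha N\rceil$ poor hubs.

Put $j=a|S|$. Consider the sets $U$ of $j$ long arcs with distinct heads, $a$ of them in each block of $S$. By (i), there are at most $(4eW/\alpha)^j$ such sets. On $\mathcal B$, at least $(c_0W/4)^j$ of them are disjoint from $H$.

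Suppose that $f>\eta$ on at least $j/2$ heads of $U$. Then at least $|S|/4$ blocks of $S$ contain at least $\alpha N/4$ such heads each. On $\mathcal B$, inequalities (\ref{base}) and (\ref{hardy}) give $\En(f)\ge c\eta^2WN|S|$. This exceeds $j$ if we take $\eta=CW^{-1/2}$. Summing the bound of Lemma \ref{closed} over $U$, we obtain
\begin{equation}\label{poor}
\Pb(\mathcal B)\le\Bigl(\frac{16e}{\alpha c_0}\,\eta^{1/2}\Bigr)^j\le\exp(-\alpha N2^{n-1}),
\end{equation}
provided that $W\ge W_0(d,\alpha)$.

Sum (\ref{unsound}) and (\ref{poor}) over $n$, the $L^d$ possible roots, the trees, and the sets $S$. The total tends to zero as $t\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{main}}

The probability that the cycle of the origin has more than $s$ points is continuous in $\beta$, and it decreases to $\theta(\beta)$ as $s\to\infty$. So $\theta$ is upper semicontinuous. It remains to prove lower semicontinuity at a point $\beta$ with $\theta(\beta)>0$.

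Fix $\alpha$, then a large $R$, and then a large $t$ given by Lemma \ref{sound}. Soundness and (\ref{D}) involve only finitely many edges. Hence (\ref{D}) and the hypothesis of Lemma \ref{criterion} hold at every time $\beta'$ close enough to $\beta$. We work at such a time. In this section $C$ is an absolute constant.

By Lemma \ref{criterion}, the expected number of poor hubs in $B_0$ is at most $4\alpha N$. By (\ref{D}) and the Cauchy--Schwarz inequality, the expected number of far entrances of hubs in $B_0$ that lie on finite cycles is at most
\[
c_0WN/4+(5W^2N\cdot4\alpha N)^{1/2}\le C\sqrt\alpha\,WN.
\]
Let $g(x)$ count the mixers of which $x$ is a far entrance. This is a bounded local function. Candidates are independent of the links and marks, and a candidate is isolated with probability at least $1/2$. By translation invariance,
\begin{equation}\label{finmass}
\E_{\beta'}[g(0);\ \text{the cycle of $0$ is finite}]\le C\sqrt\alpha\,\varepsilon W.
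\end{equation}

At time $\beta$, the first point of an infinite cycle in $Q_u$ is always a far entrance. By Lemma \ref{erg}, the average of $g$ along every infinite cycle is therefore at least $\varepsilon W'/\theta(\beta)\ge\varepsilon W/2$. Choose $s$ so that the event
\[
\mathcal A=\Bigl\{\frac1s\sum_{n<s}g(X_n)>\frac{\varepsilon W}3\Bigr\}
\]
has probability at least $\theta(\beta)-\alpha$ at time $\beta$. For $\beta'$ close enough to $\beta$, its probability is at least $\theta(\beta)-2\alpha$. By (\ref{finmass}), stationarity and Markov's inequality,
\[
\Pb_{\beta'}(\mathcal A\text{ holds and the cycle of $0$ is finite})\le C\sqrt\alpha.
\]
Thus $\theta(\beta')\ge\theta(\beta)-C\sqrt\alpha$ in a neighbourhood of $\beta$. Since $\alpha$ is arbitrary, $\theta$ is continuous. The remaining statements follow, because $\theta(0)=0$ and $\theta$ vanishes below $\beta_c$. \qed

\section{Proof of Lemma \ref{sound}}

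We have no a priori information on the shape of the law of $X_n$, so the blocks must be adapted to it. We construct them from the large values of its Fourier transform, as is done with Bohr sets in additive combinatorics \cite{TV}.

Put $d_s(p)=(1-f_s(p))^{1/2}$. This is the $L^2$ norm of $(1-e^{ip\cdot X_T})/\sqrt2$, where $T$ has mean $s$. It is continuous, subadditive, and invariant under the symmetries of the lattice. By stationarity, $d_s(p)=O(s|p|)$. Write $\Lambda_s(r)=\{p:d_s(p)\le r\}$ and $\nu(s)=\vol\Lambda_s(1/2)$, where the torus has volume $1$.

A geometric variable of mean $Ms$ is a sum of a geometric number, of mean $M$, of geometric variables of mean $s$. So (\ref{power}) gives, for fixed $M$ and uniformly in $p$,
\begin{equation}\label{scale}
f_{Ms}=\frac{1-d_s^2}{1+(M-1)d_s^2}+o(1).
\end{equation}
In particular, for fixed $M$ and large $s$,
\begin{equation}\label{incl}
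\Lambda_{Ms}(1/2)\subset\Lambda_s(M^{-1/2}).
\end{equation}

\begin{Lemma}\label{bohr}
Fix a power $M\ge64$ of $4$. There are arbitrarily large $s$, with integers $\ell=O(s)$ and sets $B\subset\Z^d\cap[-\ell,\ell]^d$, such that $\nu=\nu(s)$ satisfies
\begin{equation}\label{bohr1}
\nu\le s^{-1.4},\qquad c\le\nu|B|\le C,\qquad
\vol\Lambda_s(M^{-1/2})\ge M^{-2d}\nu.
\end{equation}
Moreover, for $x,y$ in neighbouring blocks and all $p$,
\begin{equation}\label{bohr2}
|1-e^{ip\cdot(x-y)}|\le C\,d_s(p).
\end{equation}
Here $c,C>0$ depend only on $d$.
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{bohr}]
Let $I_s=\{a\in\mathbb T:d_s(ae_1)\le1/2\}$. Its measure tends to zero by Lemma \ref{indep}. For fixed $n$ and large $s$, the $n$-fold sumset of $I_{4n^2s}$ is contained in $I_s$, by (\ref{incl}). Raikov's theorem \cite{Raikov} states that $|A+A'|\ge\min(1,|A|+|A'|)$ for nonempty compact subsets of the circle. Hence $|I_{4n^2s}|\le|I_s|/n$. Taking $n$ large, we get $|I_s|\le s^{-1/2+o(1)}$ along powers of $2$.

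By reflection and subadditivity, every $p\in\Lambda_s(1/4)$ has $2p_i\in I_s$ for all $i$. So $\nu(16s)\le|I_s|^d$, which gives the first bound in (\ref{bohr1}) because $d\ge3$.

Since $d_s(p)=O(s|p|)$, we have $s^{2d}\nu(s)\to\infty$. Let $s$ minimize this quantity over the powers of $2$ exceeding a large threshold. Then $\nu(M's)\ge M'^{-2d}\nu(s)$ for every power $M'$ of $2$. By (\ref{incl}), we obtain the last bound in (\ref{bohr1}), and also $\vol\Lambda_s(1/8)\ge c\nu$.

Let $\varphi=(1/2-d_s)_+$. On $\Lambda_s(1/8)$ we have $\varphi*\varphi\ge c\nu$. The Fourier coefficients of $\varphi$ therefore satisfy
\[
|\hat\varphi|\le\nu,\qquad\sum_x|\hat\varphi(x)|^2\le\nu,\qquad
\sum_x|\hat\varphi(x)|^4\ge c\nu^3.
\]
For a small $c'=c'(d)$, the set $B=\{x:|\hat\varphi(x)|\ge c'\nu\}$ thus has size of order $1/\nu$. Also
\[
|1-e^{ip\cdot x}|\,|\hat\varphi(x)|\le\|\varphi-\varphi(\cdot+p)\|_1\le2\nu\,d_s(p).
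\]
So $|1-e^{ip\cdot x}|\le Cd_s(p)$ for $x\in B$. Letting $p\to0$ shows that $\ell=\max_{x\in B}\|x\|_\infty$ is $O(s)$. The set $B$ has the symmetries of the lattice, so $\pm2\ell e_i\in B+B$ for all $i$. Thus the difference $x-y$ in (\ref{bohr2}) is a sum of six elements of $B$, and (\ref{bohr2}) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sound}]
We shall choose $M$ large and then $\lambda$ small, depending only on $d$ and $\alpha$. After that we take $R$ large, and finally let $s\to\infty$ as in Lemma \ref{bohr}. Set
\begin{equation}
t=Ms,\qquad\rho=\frac{\lambda\theta}{Wt},\qquad J=2d+1.
\end{equation}
Then $N\ge t^{1/3}$ for large $s$. Given the candidates, the isolated ones contribute independently to the two counts in (i). So (i) fails with probability exponentially small in $N$, by (\ref{D}) and the usual bounds for sums of bounded variables with finite range of dependence.

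To verify (ii), fix neighbouring blocks $B_{z'}$ and $B_z$. Below, $A\subset B_{z'}$ and $A'\subset B_z$, and such sets are called \emph{large} if they have at least $\alpha N/4$ elements. Introduce independent traps of density $1/(2t)$. In Steps 1--3 the constants $c,C$ depend only on $d$.

\medskip\noindent\emph{Step 1: the mean number of connections.}
For an outgoing infinite strand of $Q$, let $n_v\ge1$ be the step of its last visit to $Q_v$. Define
\[
h(v)=\E\sum w(n_v),\qquad
w(n)=t\,\Pb(T_1+\dots+T_J=n)\le C\bigl(1-1/(2t)\bigr)^n,
\]
where the sum runs over those outgoing infinite strands that visit $Q_v$. Thus $c\,h(v)$ is a lower bound for the expected number of them that reach $Q_v$ before a trap.

The number of cubes last visited at a given step has mean $W/\theta$ under $\Pb_\infty$. We claim that, uniformly in $p$,
\begin{equation}\label{hhat}
\rho\sum_vh(v)e^{ip\cdot v}=\lambda W\bigl(f_t(p)^J+o(1)\bigr).
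\end{equation}
If $p\to0$, then $w(n)e^{ip\cdot X_n}$ varies slowly. Lemma \ref{erg} then allows us to replace the last-visit counts at both ends of the path by their means, and (\ref{power}) gives (\ref{hhat}). If $p$ tends to a nonzero limit, both sides tend to zero, by Lemmas \ref{erg} and \ref{indep}.

Write $\rho h=\lambda W(\kappa_1+\kappa_2)$. Here $\hat\kappa_1$ is the $J$-th power of the fraction in (\ref{scale}) on $\Lambda_s(r_0)$, and zero elsewhere. The constant $r_0=r_0(d)<1/2$ is chosen so that (\ref{bohr2}) gives $\cos(p\cdot(x-y))\ge1/2$ on $\Lambda_s(r_0)$. We take $M\ge r_0^{-2}$. The fraction is nonnegative on $\Lambda_s(r_0)$ and at least $1/3$ on $\Lambda_s(M^{-1/2})$. Outside $\Lambda_s(r_0)$ its modulus is at most $C/M$. Hence
\begin{equation}\label{kappa}
\kappa_1(y-x)\ge\frac{cM^{-2d}}{|B|}\quad(x\in B_{z'},\ y\in B_z),\qquad
\|\hat\kappa_2\|_\infty\le CM^{-J}.
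\end{equation}
We also have $\|\kappa_2\|_2^2=o(\rho)$. Indeed, $\|\kappa_1\|_2^2\le\nu$. Moreover $\|h\|_2^2=o(t)$, because $\sum_vh(v)=O(t)$ and $h(v)\to0$ as $|v|\to\infty$, uniformly in $t$, by Lemma \ref{indep}(a).

\medskip\noindent\emph{Step 2: random positions.}
Let $P$ contain each site of $B_{z'}\cup B_z$ independently with probability $\rho$. We use the sampling argument of \cite{RV}. For a real matrix $E$, put
\[
\|E\|=\max_{\sigma_y=\pm1}\sum_x\Bigl|\sum_yE_{xy}\sigma_y\Bigr|.
\]
Keep each row with probability $\rho$. By symmetrization and the contraction principle, the expected norm of the resulting matrix is at most $\rho\|E\|+4\sum_y(\rho\sum_xE_{xy}^2)^{1/2}$. The same holds for columns. Applying both bounds to $E_{xy}=\kappa_2(y-x)$ gives
\[
\E\max_{A,A'\subset P}\Bigl|\frac1\rho\sum_{x\in A,\,y\in A'}\kappa_2(y-x)\Bigr|
\le N\bigl(\|\hat\kappa_2\|_\infty+8\rho^{-1/2}\|\kappa_2\|_2\bigr)\le CM^{-J}N.
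\]
For large sets, the corresponding sum with $\kappa_1$ is at least $cM^{-2d}\alpha^2N$. Since $J>2d$, we can fix $M$ and $c_1=c_1(d,\alpha)>0$ so that, with probability at least $0.99$,
\begin{equation}\label{pairs}
\sum_{x\in A,\,y\in A'}h(y-x)\ge c_1\lambda WN\quad\text{for all large }A,A'\subset P.
\end{equation}

For distinct $u,v,w\in P$, consider the expected number of outgoing infinite strands of $Q_u$ that visit both $Q_v$ and $Q_w$ before a trap. Let $Y(P)$ be the sum of these numbers. By Lemma \ref{erg},
\begin{equation}\label{triples}
\E Y(P)\le CNW(\rho Wt/\theta)^2=C\lambda^2WN.
\end{equation}

Suppose that the cubes of a fixed set $P$ are disjoint, and cut the process at all of them. Let $X_P(A,A')$ count the trap-free strands from the cubes of $A$ to those of $A'$. Its mean is at least $c\sum_{A\times A'}h-Y(P)$. Call $P$ \emph{regular} if
\[
c\sum_{A\times A'}h-Y(P)\ge c_2\lambda WN\quad\text{for all large }A,A'\subset P,
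\]
where $c_2=cc_1/2$. For small $\lambda$, the random set $P$ is regular with probability at least $0.98$. Subsets of regular sets are regular. The set $P^*$ of hubs in the two blocks can be coupled to be a subset of $P$. So $P^*$ is regular with probability at least $0.98$ as well.

\medskip\noindent\emph{Step 3: the actual connections.}
Let $P$ be a possible value of $P^*$, and let $\mathcal D$ be an event determined by the counts $X_P$. These counts are the same whether the windows of $P$ are mixers or are empty. Therefore
\[
\Pb(P^*=P,\ \mathcal D)\le\rho^{|P|}\,\Pb(\mathcal D\mid\text{the windows of $P$ are empty})
\le(2\rho)^{|P|}\,\Pb(\mathcal D).
\]
By (\ref{tail}), the probability that $P^*$ is regular and $X_{P^*}(A,A')\le c_2\lambda WN/2$ for some large $A,A'$ is at most
\[
\sum_P(2\rho)^{|P|}\,2^{|P|}\cdot2e^{-c_2\lambda WN/70}
\le2\exp\bigl(8N-c_2\lambda WN/70\bigr).
\]
This tends to zero once $W$ is large.

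A strand counted by $X_{P^*}$ is an arc of $\Gamma$ unless it passes a hub of another block. In that case it starts at a hub of our two blocks and meets two further hubs before a trap. An infinite cycle meets new mixers at rate $\varepsilon W'/\theta$, and each is a candidate with probability $\rho/\varepsilon$. As in (\ref{triples}), the expected number of such strands is at most $C\lambda^2WN$; the finite excursions from a cube contribute only $o(N)$.

Let $X(A,A')$ be the number of trap-free arcs of $\Gamma$ from $A$ to $A'$. If $\lambda$ was chosen small enough, then with probability at least $0.9$,
\begin{equation}\label{weak}
X(A,A')\ge c_2\lambda WN/4\quad\text{for all large sets of hubs }A,A'.
\end{equation}

\medskip\noindent\emph{Step 4: improving the probability.}
In this step $C$ may depend on everything except $s$ and $q$. Construct the process from a background family of links and independent variables $\xi=(\xi_w)_{w\in\Z^d}$. The variable $\xi_w$ says whether $w$ is a candidate, and contains a private copy of its window and mark. This copy replaces the background when $w$ is an isolated candidate. The resulting law is the correct one, and $\xi$ determines the hubs. Define
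\[
Z=\min_{A,A'}\Bigl\{\E[X(A,A')\mid\xi]+|Q|\bigl(\alpha N/4-|A|\bigr)_++|Q|\bigl(\alpha N/4-|A'|\bigr)_+\Bigr\},
\]
where $A,A'$ range over all sets of hubs in the two blocks. Adding one hub to $A$ or $A'$ adds at most $|Q|$ arcs. So (\ref{weak}) and (i) imply $\E Z\ge c_2\lambda WN/5$.

Let $Z^{(w)}$ be obtained by resampling $\xi_w$, and put $V=\sum_w\E[(Z-Z^{(w)})^2\mid\xi]$. The moment form of the Efron--Stein inequality \cite[Theorem 2]{BBLM} states that
\begin{equation}\label{ES}
\|Z-\E Z\|_q\le C\sqrt q\,\|\sqrt V\|_q\qquad(q\ge2).
\end{equation}

Resampling $\xi_w$ has no effect unless $w$ is a candidate before or after it. In any case it changes nothing beyond distance $4R'$ from $w$. Let $p_w$ be the expected number, given $\xi$, of arcs leaving hubs of $B_{z'}$ that come within distance $5R'$ of $w$ before a trap. Then
\[
|Z-Z^{(w)}|\le C\bigl(p_w+\mathbf 1\{w\text{ is within $5R'$ of the two blocks}\}\bigr).
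\]
Each arc counted by $p_w$ occupies a nearby line at time $0$ or $\tau$, or uses a nearby background link. Hence $p_w\le C$. Put $a_w=\rho+\mathbf 1\{w\text{ is a candidate}\}$. We conclude that $V\le C\,\E[V_0\mid\xi]$, where
\[
V_0=\sum_{w\text{ near the two blocks}}a_w
+\sum_{\substack{u\in B_{z'}\\u\text{ a candidate}}}\ \sum_{w\in S_u}a_w.
\]
Here $S_u$ is the $5R'$-neighbourhood of the $|Q|$ paths from $Q_u$, each followed until it meets a trap or returns to $Q_u$.

The number of jumps of a path in one round is Poisson with mean $2d\beta$, and the number of rounds is dominated by an independent geometric variable. So $\bigl\||S_u|\bigr\|_q\le Cq^2t$. The candidates are independent of these paths. Expanding the $q$-th power, and using H\"older's inequality and the moments of the binomial law, we get $\|V_0\|_q\le Cq^3N$ for integers $q\le N$. Thus (\ref{ES}) gives $\|Z-\E Z\|_q\le Cq^2\sqrt N$. Taking $q=\lceil N^{1/5}\rceil$, we obtain
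\begin{equation}
\Pb(Z<c_2\lambda WN/10)\le\exp(-N^{1/5}).
\end{equation}

Finally, condition on $\xi$ with $Z\ge c_2\lambda WN/10$ and with at most $4N$ hubs in the two blocks. Apply (\ref{tail}) to each of the at most $2^{4N}$ pairs of large sets. For large $W$, all of them have $X(A,A')\ge c_2\lambda WN/20$, except with probability $e^{-N}$. By the moment bound for $|S_u|$, the probability that one of these trap-free arcs travels farther than $t^3/2$ is at most $e^{-\sqrt t}$.

Sum over the $2d$ neighbours of $z$, and recall that $N\ge t^{1/3}$. This proves the lemma with $c_0=\min(\alpha/2,\,c_2\lambda/20)$.
\end{proof}

\section{Final remarks}

Lemmas \ref{sound} and \ref{criterion} show that whenever infinite cycles exist, this is certified by the probability of one event in a finite box. We obtain no bound on the size of the box, since Lemmas \ref{erg} and \ref{many} are qualitative. For the same reason the proof gives no modulus of continuity for $\theta$.

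Theorem \ref{main} neither uses nor asserts that $\beta_c$ is finite; for $d\ge5$ this is proved in \cite{ES}. We also do not prove that $\{\beta:\theta(\beta)>0\}$ is an interval. The theorem applies to every boundary point of this set.

\begin{thebibliography}{99}
\bibitem{BEST} T. van Aardenne-Ehrenfest, N.G. de Bruijn, Circuits and trees in oriented linear graphs, Simon Stevin 28 (1951).
\bibitem{Angel} O. Angel, Random infinite permutations and the cyclic time random walk, in: Discrete Random Walks, DMTCS Proceedings (2003).
\bibitem{BBLM} S. Boucheron, O. Bousquet, G. Lugosi, P. Massart, Moment inequalities for functions of independent random variables, Ann. Probab. 33 (2005).
\bibitem{CL} X. Chen, K. Liu, An FPRAS for counting common bases of two matroids, arXiv:2610.06724.
\bibitem{ES} D. Elboim, A. Sly, Infinite cycles in the interchange process in five dimensions, arXiv:2211.17023.
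\bibitem{Freedman} D.A. Freedman, On tail probabilities for martingales, Ann. Probab. 3 (1975).
\bibitem{GZ} N. Gladkov, A. Zimin, Bond percolation does not simulate site percolation, arXiv:2404.08873.
\bibitem{GM} G.R. Grimmett, J.M. Marstrand, The supercritical phase of percolation is well behaved, Proc. Roy. Soc. London A 430 (1990).
\bibitem{Hammond} A. Hammond, Sharp phase transition in the random stirring model on trees, Probab. Theory Related Fields 161 (2015).
\bibitem{Isaev} M.I. Isaev, Asymptotic behaviour of the number of Eulerian circuits, arXiv:1104.3046.
\bibitem{LS} R. Lyons, O. Schramm, Indistinguishability of percolation clusters, Ann. Probab. 27 (1999).
\bibitem{MR} B.D. McKay, R.W. Robinson, Asymptotic enumeration of Eulerian circuits in the complete graph, Combin. Probab. Comput. 7 (1998).
\bibitem{OAI} OpenAI, Critical bond and site percolation on the cubic lattice, preprint (2026), github.com/openai/math.
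\bibitem{Quas} A.N. Quas, Infinite paths in a Lorentz lattice gas model, Probab. Theory Related Fields 114 (1999).
\bibitem{Raikov} D.A. Raikov, On the addition of point-sets in the sense of Schnirelmann, Mat. Sbornik 5 (1939).
\bibitem{Rath} B. R\'ath, A short proof of the phase transition for the vacant set of random interlacements, Electron. Commun. Probab. 20 (2015).
\bibitem{RV} M. Rudelson, R. Vershynin, Sampling from large matrices: an approach through geometric functional analysis, J. ACM 54 (2007).
\bibitem{Schramm} O. Schramm, Compositions of random transpositions, Israel J. Math. 147 (2005).
\bibitem{TV} T. Tao, V. Vu, Additive Combinatorics, Cambridge University Press, 2006.
\bibitem{Toth} B. T\'oth, Improved lower bound on the thermodynamic pressure of the spin 1/2 Heisenberg ferromagnet, Lett. Math. Phys. 28 (1993).
\end{thebibliography}

\end{document}
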